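\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\free}[1]{\mathcal{F}(#1)}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\da}[2]{\langle #1,#2\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\pel}{\mathbf{P}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\aspan}{span}
\DeclareMathOperator{\dist}{dist}
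\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title{Lipschitz-free spaces and a Ribe theorem for subquotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the Lipschitz-free space over a Banach space $X$ embeds linearly into the one over a Banach space $Y$, then the finite-dimensional subspaces of $X$ are uniformly isomorphic to subquotients of $L_2(Y)$. Reflexivity, superreflexivity, Rademacher type, the UMD property and being isomorphic to a Hilbert space all pass from $Y$ to $X$. A converse for $Y=L_p$ shows that subquotients cannot be replaced by subspaces.
\end{abstract}

\maketitle

\section{Introduction}

Fix a metric space $M$ and a base point $0\in M$. The real Lipschitz functions $f$ on $M$ with $f(0)=0$ form a Banach space $\Lip_0(M)$, normed by the Lipschitz constant. The point evaluations $\delta(x)$, $x\in M$, span a predual $\free{M}$ of this space, known as the Lipschitz-free space, or free space, over $M$; see \cite{GK,We}. Below, the word `embeds', used without qualification, refers to a linear isomorphic embedding.

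A bi-Lipschitz embedding of a Banach space $X$ into a Banach space $Y$ has two linear consequences. The first belongs to the classical theory that grew out of the work of Mankiewicz and Ribe \cite{Ri,HM,BL}: the finite-dimensional subspaces of $X$ embed uniformly into $Y$, and $X$ itself embeds if it is separable and $Y$ is reflexive. The second is that $\free{X}$ embeds into $\free{Y}$. We ask how much of the first conclusion can be recovered from the second. An operator between free spaces need not be induced by any map between the underlying spaces. Moreover, invariants such as reflexivity and type say nothing when applied to $\free{X}$ itself, which contains $L_1$. Some information really is lost: the spaces $C(S)$, with $S$ infinite, compact and metrisable, all have isomorphic free spaces \cite{DF}.

Few methods are available for telling free spaces over infinite-dimensional Banach spaces apart, as Smith points out in \cite[Remark 1.2]{Sm}. The bounded approximation property is shared by $X$ and $\free{X}$ \cite{GK}. If $Y$ is superreflexive then $\free{Y}$ is weakly sequentially complete \cite{KP,ANPP}, and hence so is every $X$ whose free space embeds into $\free{Y}$. There have been two recent additions to this list. Mason \cite{Ma} used the Dunford--Pettis property to separate $\free{\R^n}$ from the free spaces over infinite-dimensional reflexive spaces. C\'uth and Kalenda \cite{CK} showed that, for separable $X$, the space $\free{X}$ is complemented in its bidual precisely when $X$ is isomorphic to a Hilbert space. Their theorem is the closest predecessor of ours, as it implies that $X$ is isomorphic to a Hilbert space if $\free{X}$ is isomorphic to a \emph{complemented} subspace of $\free{\ell_2}$. However, the property involved is special to Hilbert space and does not pass to subspaces.

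Our main result applies to every pair of Banach spaces and requires no complementation. A \emph{subquotient} is a quotient of a closed subspace or, equivalently, a closed subspace of a quotient. We call a closed convex set $K\subseteq X$ \emph{generating} if $0\in K$ and $\aspan K$ is dense in $X$.

\begin{theorem}\label{th:main}
Let $X$ and $Y$ be Banach spaces and let $1\leq r<\infty$. Suppose that $\free{X}$ embeds into $\free{Y}$, or merely that $\free{K}$ does for some generating set $K\subseteq X$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every finite-dimensional subspace of $X$ is $C$-isomorphic to a subquotient of $L_r(Y)$, where $C$ depends only on $Y$, $r$ and the distortion of the embedding.
\item If $Y$ is reflexive then so is $X$. If, in addition, $X$ is separable, then $X$ is isomorphic to a subquotient of $L_r(Y)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{co:main}
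If $\free{X}$ embeds into $\free{Y}$, then each of the following properties passes from $Y$ to $X$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item reflexivity;
\item having type $p$;
\item having both non-trivial type and cotype $q$;
\item being isomorphic to a Hilbert space;
\item superreflexivity and, more precisely, having an equivalent $p$-uniformly smooth norm, or an equivalent $q$-uniformly convex norm;
\item the UMD property.
\end{enumerate}
\end{corollary}

In particular, each of these properties of $X$ is determined by the isomorphism class of $\free{X}$. Apart from (d), we are not aware of an earlier proof of even this weaker statement. Reflexivity cannot simply be omitted from Theorem \ref{th:main}~(ii): Aharoni's theorem \cite[Chapter 7]{BL} implies that $\free{\ell_1}$ embeds into $\free{c_0}$, whereas every subquotient of $L_2(c_0)$ has separable dual.

The quotients in Theorem \ref{th:main} have no counterpart in the classical theory. Our second result shows that they belong there, and that part (ii) is exact for the spaces $L_p$.

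\begin{theorem}\label{th:converse}
Let $1<p<\infty$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item A separable Banach space is isomorphic to a subquotient of $L_p$ if and only if it has a compact generating set $K$ such that $\free{K}$ embeds into $\free{L_p}$.
\item If $p<2$, there is a separable superreflexive space $X$ such that $\free{X}$ embeds into $\free{L_p}$, although the finite-dimensional subspaces of $X$ do not embed uniformly into $L_p$, or even into $L_1$.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{th:main} has three steps. First, we differentiate the embedding in a dense sequence of directions $e_j$ of $X$ and represent the derivatives by vector fields $w_j$ over a single measure space. Second, we test the embedding on a plane wave of high frequency. Such a wave can be transported to zero along any direction transverse to its fronts. After the embedding has been applied, a different direction can be chosen at each point of the measure space, and this forces the $w_j$ to be linearly independent, pointwise and in a quantitative sense (Lemma \ref{lm:key}). Third, a change of density and a stopping time turn these $L_1$ estimates into a quotient map.

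Several ingredients have precedents. Averaging derivatives over a Hilbert cube comes from \cite{GK}. Lemma \ref{lm:tight} is a version for vector measures of the compact reduction principle of \cite{ANPP}. Vector fields were used to represent $\free{\R^n}$ in \cite{CKK}, and Fourier analysis was used to obstruct embeddings of $\free{\R^2}$ in \cite{NS}, following Kislyakov. Lemma \ref{lm:key} exploits the fact that differentiation commutes with smooth multipliers up to a lower-order term. This is also the mechanism in \cite{Bo84,KP,Ma} and in Tartar's localisation principle \cite{Ta}. The change of density is in the spirit of Rosenthal \cite{Ro}.

Section \ref{sec:prelims} collects the background. Theorem \ref{th:main} and Corollary \ref{co:main} are proved in Section \ref{sec:main}, and Theorem \ref{th:converse} in Section \ref{sec:converse}, which closes with some questions. Before starting, we return to the remark that prompted this work.

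\begin{remark}
Let $\pel$ be Pe{\l}czy\'nski's universal basis space, and recall that $\pel\cong\free{\pel}$ \cite{GK}. Smith \cite{Sm} proved that the complete separable metric spaces $M$ with $\free{M}\cong\pel$ form a complete analytic set, and asked whether the Banach spaces constructed by Bossard could be used for this purpose. They can. Bossard \cite{Bos} assigns to each tree $T$, in a Borel way, a separable Banach space $U(T)$ which is isomorphic to $\pel$ if $T$ is ill-founded and is reflexive otherwise. By Theorem \ref{th:main}~(ii), $\free{U(T)}\cong\free{\pel}$ if and only if $T$ is ill-founded. Thus even the class of separable \emph{Banach} spaces $X$ with $\free{X}\cong\pel$ fails to be Borel.
\end{remark}

\section{Notation and preliminaries}\label{sec:prelims}

Banach spaces are non-zero and, unless stated otherwise, real. Our notation follows \cite{AK}. We write $L_p=L_p[0,1]$ and $L_r(Y)=L_r([0,1];Y)$. We say that $X$ $D$-embeds into $Y$ if some operator $T:X\to Y$ satisfies $\n{x}\leq\n{Tx}\leq D\n{x}$ for all $x$. The space $Y$ has type $p\in(1,2]$ with constant $\tau$ if
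\begin{equation}\label{eq:type}
\E\Big\|\sum_i\epsilon_iy_i\Big\|\leq\tau\Big(\sum_i\n{y_i}^p\Big)^{1/p}
\end{equation}
for all finite families in $Y$, where the $\epsilon_i$ are independent random signs. This inequality passes to biduals, subspaces and quotients. By a theorem of Pisier, if $Y$ has no type $p>1$ then every $\ell_1^n$ $2$-embeds into $Y$.

We shall recognise quotients as follows. Let $(e_j)$ be unit vectors in $X$ whose closed convex hull contains $cB_X$, and let $(V_j)$ be vectors in another Banach space such that
\begin{equation}\label{eq:quotient}
\sup_j\n{V_j}\leq C\qquad\text{and}\qquad\Big\|\sum_ja_je_j\Big\|\leq\Big\|\sum_ja_jV_j\Big\|,\quad a\in c_{00}.
\end{equation}
Then $V_j\mapsto e_j$ extends to a contraction on the closed span of the $V_j$. By the iteration in the proof of the open mapping theorem, $X$ is $(C/c)$-isomorphic to a quotient of this span.

We turn to free spaces. The isometry class of $\free{M}$ does not depend on the base point. If $0\in A\subseteq M$, we regard $\free{A}$ as the closed span of $\delta(A)$ in $\free{M}$. We need two further results.
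\begin{enumerate}[label=(F\arabic*)]
\item\label{F:ball} For every Banach space $Y$, we have $\free{Y}\cong\free{B_Y}$ \cite[Corollary 3.3]{Ka}.
\item\label{F:cap} If $M$ is bounded and complete, and the sets $A_j\subseteq M$ are closed and contain $0$, then $\bigcap_j\free{A_j}=\free{\bigcap_jA_j}$ \cite{AP}.
\end{enumerate}

Now let $Y$ be separable and put $B=B_Y$. A Lipschitz function $\chi:B\to\R$ defines an operator $W_\chi$ on $\free{B}$ by $W_\chi\delta(y)=\chi(y)\delta(y)$, as in \cite{AP}. These operators commute, and
\[
\n{W_\chi}\leq\n{\chi}_\infty+\Lip(\chi),\qquad W_\chi^*h=\chi h.
\]

Fix a separable closed $1$-norming subspace $Z\subseteq Y^*$, taking $Z=Y^*$ if $Y$ is reflexive. Then $Z^*$ is a quotient of $Y^{**}$. Let $\mathcal{C}$ be the algebra of functions $h=\varphi(z_1,\ldots,z_n)$ on $B$, where $n\in\N$, $z_i\in Z$ and $\varphi\in C^1(\R^n)$. The derivative $\nabla h:B\to Z$ of such a function is bounded and continuous. Put $\mathcal{C}_0=\{h\in\mathcal{C}:h(0)=0\}$.

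\begin{lemma}\label{lm:norming}
If $m\in\free{B}$ then $\n{m}=\sup\{\da{h}{m}:h\in\mathcal{C}_0,\ \n{\nabla h}_\infty\leq1\}$.
\end{lemma}

\begin{proof}
We may assume that $m\in\free{A}$, with $A$ finite. Let $f\in B_{\Lip_0(A)}$ norm $m$ and let $\ep\in(0,1)$. Choose $z_1,\ldots,z_n\in B_Z$ so that $P=(z_i):Y\to\ell_\infty^n$ satisfies $\n{Py-Py'}\geq(1-\ep)\n{y-y'}$ on $A$. McShane's theorem gives a $1$-Lipschitz function $\varphi$ on $\ell_\infty^n$ with $\varphi\circ P=(1-\ep)f$ on $A$. Now mollify $\varphi$, subtract its value at $0$ and compose with $P$.
\end{proof}

By a \emph{field} we mean a weak$^*$-measurable map $w$ into $Z^*$. As $Z$ is separable, $\n{w}$ is measurable. We use Singer's representation theorem in the following form (see \cite[Chapter 1]{CM}). If $S$ is a compact metric space, then every bounded functional on $C(S;Z)$ can be written as $\Phi\mapsto\int\da{\Phi}{w}\dd\pi$, where $\pi$ is a finite positive Borel measure and $w$ is a field with $\n{w}=1$. Moreover, for any field $w$ with integrable norm, this formula defines a functional of norm $\int\n{w}\dd\pi$.

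The last lemma of this section is due to C\'uth and Doucha \cite{CD}; a discrete version appears in \cite{KN}. It is needed only in Section \ref{sec:converse}.

\begin{lemma}\label{lm:orbit}
Let a compact group $H$ act continuously by isometries on a metric space $M$, and give $M/H$ the metric $d(Hx,Hy)=\min_{h\in H}d(hx,y)$. Then $\free{M/H}$ embeds isometrically into $\free{M}$.
\end{lemma}

\begin{proof}
The map $Hx\mapsto\int_H(\delta(hx)-\delta(h0))\dd h$ is $1$-Lipschitz. Its linearisation has a contractive left inverse, namely the linearisation of the quotient map $M\to M/H$.
\end{proof}

\section{The proof of Theorem \ref{th:main}}\label{sec:main}

In the lemmas of this section, $Y$ is separable and $B$, $Z$ and $\mathcal{C}$ are as above. Let $\lambda$ be the product Lebesgue measure on $\I=[0,1]^\N$, and put $\Omega=\I\times B$. We write points of $\Omega$ as $\omega=(t,y)$. Given $0\in A\subseteq B$, let $\mathcal{M}(A)$ be the Banach space of $\free{A}$-valued Borel measures $\nu$ on $\I$ whose variation $|\nu|$ is finite and satisfies $|\nu|\ll\lambda$, with the norm $\n{\nu}=|\nu|(\I)$. The first two lemmas represent such measures by fields on $\Omega$.

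\begin{lemma}\label{lm:tight}
The union of the spaces $\mathcal{M}(S)$, where $S\subseteq B$ is compact, convex and contains $0$, is dense in $\mathcal{M}(B)$.
\end{lemma}

\begin{proof}
Let $\nu\in\mathcal{M}(B)$ and $\ep,s>0$. We claim that $\n{\nu-W_\kappa\nu}\leq\ep$ for some Lipschitz function $\kappa$ which vanishes outside finitely many balls of radius $2s$. Take a dense sequence $(y_i)$ in $B$ and set
\[
d_n(y)=\min_{i\leq n}\n{y-y_i},\qquad\kappa_n=\min\{1,(2-d_n/s)^+\},\qquad\kappa_n'=(1-d_n/s)^+.
\]
Suppose that $\n{W_{1-\kappa_n}\nu}>\ep$ for all $n$. The operators $W_{\kappa_n'}$ are uniformly bounded and converge strongly to the identity. Since the variation is lower semicontinuous under setwise convergence, there are $n_1<n_2<\cdots$ such that
\[
\n{W_{\chi_j}\nu}>\ep,\qquad\text{where }\chi_j=\kappa'_{n_{j+1}}(1-\kappa_{n_j}).
\]
If $\chi_j(y)\neq0$ then $d_{n_{j+1}}(y)<s<d_{n_j}(y)$, and for a given $y$ this happens for at most one $j$. If $h_j\in B_{\Lip_0(B)}$, then each $\chi_jh_j$ is $(1+2/s)$-Lipschitz, so any finite sum $\sum_j\chi_jh_j$ is $(2+4/s)$-Lipschitz. Hence $\sum_j\n{W_{\chi_j}m}\leq(2+4/s)\n{m}$ for all $m\in\free{B}$. By passing to common refinements of partitions of $\I$, we obtain $\sum_j\n{W_{\chi_j}\nu}\leq(2+4/s)\n{\nu}$. This contradiction proves the claim.

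Put $\nu_0=\nu$ and apply the claim repeatedly. We get measures $\nu_j=W_{\kappa^{(j)}}\nu_{j-1}$ with $\n{\nu_j-\nu_{j-1}}\leq2^{-j}\ep$, where $\kappa^{(j)}$ vanishes outside a finite union $A_j\ni0$ of closed balls of radius $2^{-j}$. Because the multipliers commute, $\nu_l\in\mathcal{M}(A_j)$ whenever $l\geq j$. By \ref{F:cap}, the limit of the $\nu_l$, which is within $\ep$ of $\nu$, belongs to $\mathcal{M}(\bigcap_jA_j)$. The set $\bigcap_jA_j$ is closed and totally bounded, and we let $S$ be its closed convex hull.
\end{proof}

\begin{lemma}\label{lm:fields}
Let $\nu_j\in\mathcal{M}(B)$, $j\in\N$. There is a Borel probability measure $\pi$ on $\Omega$ whose first marginal is absolutely continuous with respect to $\lambda$, and there are fields $w_j$ on $\Omega$, such that $\int\n{w_j}\dd\pi\leq2\n{\nu_j}$ and
\begin{equation}\label{eq:fields}
\Big\langle h,\int\rho\dd\nu_j\Big\rangle=\int\rho(t)\da{\nabla h(y)}{w_j(t,y)}\dd\pi(t,y),\qquad\rho\in C(\I),\ h\in\mathcal{C}_0.
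\end{equation}
\end{lemma}

\begin{proof}
First consider a single $\nu\in\mathcal{M}(S)$, with $S$ compact and convex. Given a finite sum $\Phi(t,y)=\sum_l\rho_l(t)\nabla h_l(y)$ in $C(\I\times S;Z)$, where $\rho_l\in C(\I)$ and $h_l\in\mathcal{C}_0$, put
\[
\ell(\Phi)=\sum_l\Big\langle h_l,\int\rho_l\dd\nu\Big\rangle.
\]
This is a limit of Riemann sums $\sum_i\da{\sum_l\rho_l(t_i)h_l}{\nu(A_i)}$. By convexity, the Lipschitz constant of $\sum_l\rho_l(t_i)h_l$ on $S$ is at most $\max_{y\in S}\n{\Phi(t_i,y)}$. Therefore
\[
|\ell(\Phi)|\leq\int\max_{y\in S}\n{\Phi(t,y)}\dd|\nu|(t).
\]
In particular $\ell$ is well defined, and by the Hahn--Banach theorem it extends to $C(\I\times S;Z)$ with the same bound. Represent the extension by a measure $\pi_\nu$ and a field $w_\nu$ with $\n{w_\nu}=1$. For continuous $\rho\geq0$ on $\I$, the functional $\Phi\mapsto\ell(\rho\Phi)$ has norm $\int\rho\dd\pi_\nu$, and this is at most $\int\rho\dd|\nu|$. Thus the first marginal of $\pi_\nu$ is dominated by $|\nu|$.

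In general, Lemma \ref{lm:tight} lets us write $\nu_j=\sum_i\nu_{ji}$, where each $\nu_{ji}$ is of the kind just considered and $\sum_i\n{\nu_{ji}}\leq2\n{\nu_j}$. Let $\pi_{ji}$ and $w_{ji}$ be the corresponding measures and fields. Take a probability measure $\pi$ which is a combination of the $\pi_{ji}$ with strictly positive coefficients (if they all vanish, there is nothing to prove). Set $w_j=\sum_i(\mathrm{d}\pi_{ji}/\mathrm{d}\pi)w_{ji}$. The series converges absolutely almost everywhere, and \eqref{eq:fields} follows by summation, as $\nabla h$ is bounded.
\end{proof}

We now fix the setting for the next four lemmas. Let $X$ be separable, let $K\subseteq X$ be generating, and suppose that $\free{K}$ $D$-embeds into $\free{B}$. We normalise the embedding $T$ so that
\[
2\n{m}\leq\n{Tm}\leq2D\n{m},\qquad m\in\free{K},
\]
and put $L=4D$. Choose a countable dense $\Q$-linear subspace of $\aspan K$. Let $(e_j)_{j\in\N}$ list the normalisations of its non-zero elements, and let $X_0=\aspan\{e_j:j\in\N\}$. For $a\in c_{00}$ we write $e_a=\sum_ja_je_j$.

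Each $e_j$ is a positive multiple of $k_j-k_j'$ for some $k_j,k_j'\in K$. Choose $\alpha_j>0$ with $\sum_j\alpha_j(1+\n{k_j}+\n{k_j'})\leq1$, and define a continuous map $x:\I\to K$ by
\[
x(t)=\sum_j\alpha_j\big(t_jk_j+(1-t_j)k_j'\big).
\]
There are $\beta_j>0$ such that the operators $\partial_a=\sum_ja_j\beta_j\,\partial/\partial t_j$, $a\in c_{00}$, satisfy $\partial_ax=e_a$. If $f\in\Lip_0(K)$ then, by the theorems of Rademacher and Fubini, $\partial_a(f\circ x)$ exists almost everywhere and is bounded by $\Lip(f)\n{e_a}$. Hence
\[
\da{f}{J_a\rho}=\int\rho\,\partial_a(f\circ x)\dd\lambda
\]
defines an operator $J_a:L_1(\lambda)\to\Lip_0(K)^*$, depending linearly on $a$, with $\n{J_a}\leq\n{e_a}$. Call $\rho$ a test function for $a$ if it belongs to $C_c^\infty((0,1)^n)$ for some $n$ such that $a$ is supported in $\{1,\ldots,n\}$. For such $\rho$, integration by parts gives the Bochner integral
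\[
J_a\rho=-\int\partial_a\rho(t)\,\delta(x(t))\dd\lambda(t).
\]
Test functions are dense in $L_1(\lambda)$, so $J_a$ takes values in $\free{K}$.

Write $J_j$ for the operator corresponding to the $j$th unit vector of $c_{00}$. Apply Lemma \ref{lm:fields} to the measures $\nu_j(A)=TJ_j1_A$, which satisfy $|\nu_j|\leq2D\lambda$. With $w_a=\sum_ja_jw_j$, we obtain $\int\n{w_j}\dd\pi\leq L$ and
\begin{equation}\label{eq:rep}
\da{h}{TJ_a\rho}=\int\rho\,\da{\nabla h}{w_a}\dd\pi,\qquad a\in c_{00},\ \rho\in C(\I),\ h\in\mathcal{C}_0.
\end{equation}

The next lemma is the heart of the proof. Its point is that the minimum is taken inside the integral.

\begin{lemma}\label{lm:key}
Let $\xi\in X^*$, and let $a^1,\ldots,a^n\in c_{00}$ satisfy $\xi(e_{a^k})=1$ for all $k$. Then
\[
\int\min_{k\leq n}\n{w_{a^k}}\dd\pi\geq\frac{1}{\n{\xi}}.
\]
\end{lemma}

\begin{proof}
Put $c_N(t)=\cos(N\xi(x(t)))$, $N\in\N$. Since $\xi(e_j)\neq0$ for some $j$, the distribution of $\xi\circ x$ under $\lambda$ is absolutely continuous. The same then holds under $\pi$. Thus, if $\mu$ is either $\lambda$ or $\pi$, and $\Phi$ is Bochner $\mu$-integrable with values in any Banach space, then
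\begin{equation}\label{eq:RL}
\Big\|\int c_N\Phi\dd\mu\Big\|\to0\qquad\text{as }N\to\infty.
\end{equation}
Indeed, for simple $\Phi$ this is the Riemann--Lebesgue lemma, and the general case follows by density.

Let $m_N=J_{a^1}c_N$. The function $f_N=N^{-1}\sin(N\xi)$ is $\n{\xi}$-Lipschitz, and $\da{f_N}{m_N}=\int c_N^2\dd\lambda\to\frac12$. Hence
\begin{equation}\label{eq:lower}
\liminf_N\n{Tm_N}\geq1/\n{\xi}.
\end{equation}
Next, we claim that
\begin{equation}\label{eq:switch}
\n{J_{a^1}(\rho c_N)-J_{a^k}(\rho c_N)}\to0,\qquad\rho\in L_1(\lambda),\ k\leq n.
\end{equation}
Put $b=a^1-a^k$. It suffices to consider a test function $\rho$ for $b$. As $\xi(e_b)=0$, we have $\partial_bc_N=0$. Integration by parts gives
\[
J_b(\rho c_N)=-\int c_N(t)\,\partial_b\rho(t)\,\delta(x(t))\dd\lambda(t),
\]
which tends to $0$ by \eqref{eq:RL}.

Let $\mathcal{A}$ be the span of the functions $\rho(t)\chi(y)$, where $\rho\in C(\I)$ and $\chi\in\mathcal{C}$; this is the algebraic tensor product of the two algebras. Take $\psi_1,\ldots,\psi_n\in\mathcal{A}$ with $\sum_k\psi_k=1$, and write $\psi_k=\sum_l\rho_{kl}\chi_{kl}$. By bilinearity,
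\[
Tm_N=\sum_{k,l}W_{\chi_{kl}}TJ_{a^1}(\rho_{kl}c_N).
\]
Therefore \eqref{eq:switch} yields $\n{Tm_N-m_N'}\to0$, where
\[
m_N'=\sum_{k,l}W_{\chi_{kl}}TJ_{a^k}(\rho_{kl}c_N).
\]
Given $h\in\mathcal{C}_0$, apply \eqref{eq:rep} to the functions $\chi_{kl}h\in\mathcal{C}_0$. The product rule gives
\[
\da{h}{m_N'}=\int c_N\Big\langle\nabla h,\sum_k\psi_kw_{a^k}\Big\rangle\dd\pi+\Big\langle h,\int c_N(t)\,u(t,y)\,\delta(y)\dd\pi(t,y)\Big\rangle,
\]
where $u=\sum_{k,l}\rho_{kl}\da{\nabla\chi_{kl}}{w_{a^k}}\in L_1(\pi)$ depends on neither $h$ nor $N$. The last integral is a Bochner integral in $\free{B}$, and it tends to $0$ in norm by \eqref{eq:RL}. Lemma \ref{lm:norming} and \eqref{eq:lower} now imply that
\begin{equation}\label{eq:partition}
\frac{1}{\n{\xi}}\leq\int\Big\|\sum_k\psi_kw_{a^k}\Big\|\dd\pi.
\end{equation}

Finally, partition $\Omega$ into Borel sets $A_1,\ldots,A_n$ so that on $A_k$ the minimum in the statement is attained at $k$. The unital algebra $\mathcal{A}$ consists of bounded functions and generates the Borel $\sigma$-algebra of $\Omega$. It is therefore dense in $L_1(\mu)$, where $\mathrm{d}\mu=\sum_k\n{w_{a^k}}\dd\pi$. Let $\psi_k\to1_{A_k}$ in $L_1(\mu)$ for $k\geq2$, put $\psi_1=1-\sum_{k\geq2}\psi_k$, and pass to the limit in \eqref{eq:partition}.
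\end{proof}

For $\omega\in\Omega$, $e\in X_0$ and $0\neq\xi\in X^*$, define
\[
q_\omega(e)=\inf\{\n{w_a(\omega)}:e_a=e\}\qquad\text{and}\qquad\phi_\xi(\omega)=\inf\{\n{w_a(\omega)}:\xi(e_a)=1\}.
\]
Each $q_\omega$ is a seminorm on $X_0$, and we write $q(e)$ for the function $\omega\mapsto q_\omega(e)$. Both infima are over affine subspaces of $c_{00}$, so they can be taken over countable sets that do not depend on $\omega$. In particular, $q(e)$ and $\phi_\xi$ are measurable. We have
\begin{equation}\label{eq:three}
\int q(e)\dd\pi\leq L\n{e},\qquad\int\phi_\xi\dd\pi\geq\frac{1}{\n{\xi}},\qquad\phi_\xi|\xi(e)|\leq q(e).
\end{equation}
The first inequality holds for multiples of the $e_j$, hence on our $\Q$-linear subspace. It extends to $X_0$ because seminorms on finite-dimensional spaces are continuous. The second follows from Lemma \ref{lm:key} and dominated convergence, and the third from the definitions.

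So far, the functions $\phi_\xi$ could be concentrated on arbitrarily small sets. The next two lemmas rule this out by providing a non-negative $g\in L_1(\pi)$ such that
\begin{equation}\label{eq:density}
\int\min\{\phi_\xi,g\}\dd\pi\geq\tfrac12,\qquad\xi\in S_{X^*}.
\end{equation}

\begin{lemma}\label{lm:type}
If $Y$ has type $p>1$ with constant $\tau$, then \eqref{eq:density} holds for some $g$ whose integral is bounded in terms of $p$, $\tau$ and $L$ only.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:type} holds in $Z^*$, and hence for every seminorm $q_\omega$. Let $x_1,\ldots,x_n\in X_0$ be unit vectors, and put $s_\epsilon=\sum_i\epsilon_ix_i$ and $\alpha=1/(8L)$. Define
\[
\bar q=\frac1n\sum_iq(x_i)\qquad\text{and}\qquad I_\omega=\{i\leq n:q_\omega(x_i)\leq2\bar q(\omega)/\alpha\}.
\]
At most $\alpha n/2$ indices lie outside $I_\omega$. Suppose that $\n{s_\epsilon}\geq\alpha n$, and let $\xi\in S_{X^*}$ norm $s_\epsilon$. Then $\xi(\sum_{i\in I_\omega}\epsilon_ix_i)\geq\alpha n/2$ for every $\omega$, so by \eqref{eq:three},
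\[
1\leq\int\phi_\xi\dd\pi\leq\frac{2}{\alpha n}\int q_\omega\Big(\sum_{i\in I_\omega}\epsilon_ix_i\Big)\dd\pi(\omega).
\]
The set $I_\omega$ does not depend on $\epsilon$. By \eqref{eq:type}, the average of the right-hand side over all signs is at most $4\tau L\alpha^{-2}n^{1/p-1}$. This number therefore bounds the probability that $\n{s_\epsilon}\geq\alpha n$, and so
\[
\E\n{s_\epsilon}\leq\alpha n+4\tau L\alpha^{-2}n^{1/p}.
\]

Given $\xi_1,\ldots,\xi_n\in S_{X^*}$, choose the $x_i$ so that $\xi_i(x_i)\geq\frac12$. Then $\phi_{\xi_i}\leq2q(x_i)\leq2\,\E q(s_\epsilon)$ for every $i$. Hence
\[
\int\max_{i\leq n}\phi_{\xi_i}\dd\pi\leq2L\,\E\n{s_\epsilon}\leq\frac n4+8\tau L^2\alpha^{-2}n^{1/p}.
\]
Fix $n=n(p,\tau,L)$ for which the last expression is less than $n/2$.

Start with $g=0$. As long as some $\xi\in S_{X^*}$ satisfies $\int(\phi_\xi-g)^+\dd\pi>\frac12$, replace $g$ by $\max\{g,\phi_\xi\}$. Each step raises $\int g\dd\pi$ by more than $\frac12$, so the process ends in fewer than $n$ steps. At that point $\int g\dd\pi<n/2$, and \eqref{eq:density} holds because $\min\{\phi_\xi,g\}=\phi_\xi-(\phi_\xi-g)^+$.
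\end{proof}

\begin{lemma}\label{lm:reflexive}
If $Y$ is reflexive, then \eqref{eq:density} holds for some constant function $g$.
\end{lemma}

\begin{proof}
Every $\phi_\xi$, $\xi\in S_{X^*}$, is dominated by $2q(e)$ for some unit vector $e\in X_0$. So it is enough to show that these functions $q(e)$ are uniformly integrable. If they are not, there are $\beta>0$, unit vectors $x_n\in X_0$ and disjoint Borel sets $A_n$ with $\int_{A_n}q(x_n)\dd\pi\geq\beta$. By Rosenthal's lemma, we may pass to a subsequence such that $\sum_{k\neq n}\int_{A_k}q(x_n)\dd\pi\leq\beta/2$ for all $n$ (see \cite[Chapter VII]{Di} for both steps). Then
\[
L\Big\|\sum_nb_nx_n\Big\|\geq\sum_k\int_{A_k}q\Big(\sum_nb_nx_n\Big)\dd\pi\geq\frac\beta2\sum_n|b_n|,\qquad b\in c_{00}.
\]
Consequently, for every $\epsilon\in\{-1,1\}^\N$ there is $\xi_\epsilon\in X^*$ with $\xi_\epsilon(x_n)=\epsilon_n$ for all $n$. Let $\psi(\epsilon,\omega)$ be the infimum of $q_\omega$ over the rational convex combinations of the vectors $\epsilon_nx_n$. The function $\psi$ is jointly measurable and $\psi(\epsilon,\cdot)\geq\phi_{\xi_\epsilon}$. By \eqref{eq:three}, $\int\psi(\epsilon,\omega)\dd\pi(\omega)>0$ for every $\epsilon$.

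On the other hand, Fatou's lemma gives $\liminf_nq_\omega(x_n)<\infty$ for almost every $\omega$. Fix such an $\omega$. As $Z^*=Y$ is reflexive, there are an infinite set $I\subseteq\N$ and $a^n\in c_{00}$, $n\in I$, such that $e_{a^n}=x_n$ and $y_n=w_{a^n}(\omega)$ converges weakly along $I$ to some $y$. For almost every $\epsilon$, both signs occur infinitely often on $I$. Then $y$ and $-y$, and hence $0$, lie in the closed convex hull of $\{\epsilon_ny_n:n\in I\}$. It follows that $\psi(\epsilon,\omega)=0$ for almost every $\epsilon$, which contradicts Fubini's theorem.
\end{proof}

The fields $w_j$ are only integrable, and truncating them would destroy the lower estimates. Instead, we sample points of $\Omega$ independently, and for each $j$ we wait for the first point at which the $j$th field is not too large. Given a field $V$ on a measure space $(\Sigma,\mu)$, we write $\n{V}_r=(\int\n{V}^r\dd\mu)^{1/r}$.

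\begin{lemma}\label{lm:stopping}
Let $1\leq r<\infty$, and suppose that \eqref{eq:density} holds with $\int g\dd\pi<\gamma$. Then there are fields $V_j$ on a $\sigma$-finite standard Borel measure space which satisfy \eqref{eq:quotient} for the norm $\n{\cdot}_r$, with $C$ depending only on $r$, $\gamma$ and $L$.
\end{lemma}

\begin{proof}
By adding a constant to $g$, we may assume that $g>0$ and $\int g\dd\pi=\gamma$. Put
\[
\theta=\frac{1}{4\gamma}<1,\qquad\mathrm{d}\PP=\frac{g}{\gamma}\dd\pi,\qquad v_j=\frac{w_j}{\theta g},
\]
so that $\int\n{v_j}\dd\PP\leq4L$. For $\xi\in S_{X^*}$, let $\Gamma_\xi=\{\phi_\xi\geq\theta g\}$. By \eqref{eq:density},
\[
2\theta\leq\int\min\{\phi_\xi/g,1\}\dd\PP\leq\theta+\PP(\Gamma_\xi).
\]
Thus $\PP(\Gamma_\xi)\geq\theta$. By the definition of $\phi_\xi$,
\begin{equation}\label{eq:good}
|\xi(e_a)|\leq\Big\|\sum_ja_jv_j(\omega)\Big\|,\qquad\omega\in\Gamma_\xi,\ a\in c_{00}.
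\end{equation}

Let $R=4L(4/\theta)^r$ and $U_j=\{\n{v_j}>R\}$, so that $\PP(U_j)\leq(\theta/4)^r<\theta$. Put
\[
A_{jn}=U_j^{n-1}\times(\Omega\setminus U_j)\subseteq\Omega^n.
\]
On the disjoint union $\Sigma$ of the probability spaces $(\Omega^n,\PP^n)$, $n\geq1$, define
\[
V_j(\omega_1,\ldots,\omega_n)=(2/\theta)^n\,1_{A_{jn}}(\omega_1,\ldots,\omega_n)\,v_j(\omega_n).
\]
Then
\[
\n{V_j}_r\leq\sum_{n\geq1}(2/\theta)^nR\,(\theta/4)^{n-1}=4R/\theta.
\]

For the other half of \eqref{eq:quotient}, fix $a\in c_{00}$ and $\xi\in S_{X^*}$, and let $\PP_\xi$ be $\PP$ conditioned on $\Gamma_\xi$. Then $\PP_\xi\leq\theta^{-1}\PP$. In particular $\PP_\xi(U_j)<1$, and so $\sum_n\PP_\xi^n(A_{jn})=1$ for every $j$. We apply \eqref{eq:good} at the point $\omega_n$, with the coefficients $a_j1_{A_{jn}}$, to obtain
\begin{align*}
|\xi(e_a)|&=\bigg|\sum_n\int\xi\Big(\sum_ja_j1_{A_{jn}}e_j\Big)\dd\PP_\xi^n\bigg|
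\leq\sum_n\int\Big\|\sum_ja_j1_{A_{jn}}v_j(\omega_n)\Big\|\dd\PP_\xi^n\\
&\leq\sum_n2^{-n}\int_{\Omega^n}\Big\|\sum_ja_jV_j\Big\|\dd\PP^n\leq\Big\|\sum_ja_jV_j\Big\|_r.
\end{align*}
It remains to take the supremum over $\xi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
By \ref{F:ball}, $\free{K}$ $D$-embeds into $\free{B_Y}$, where $D$ depends only on $Y$ and the original distortion. If $K_0\subseteq K$ is closed, convex, separable and contains $0$, then the image of $\free{K_0}$ lies in $\free{B_{Y_0}}$ for some separable closed subspace $Y_0\subseteq Y$. The lemmas above then apply to $K_0$, its closed span and $Y_0$.

We begin with (ii). If $X$ is separable, we may thus assume that $Y$ is separable as well. Lemmas \ref{lm:reflexive} and \ref{lm:stopping} give fields $V_j$ with values in $Z^*=Y$. By Pettis' theorem they belong to $L_r(\Sigma;Y)$, which embeds isometrically into $L_r(Y)$. The $e_j$ are dense in $S_X$, so \eqref{eq:quotient} shows that $X$ is isomorphic to a subquotient of $L_r(Y)$. Taking $r=2$, we see that $X$ is reflexive. For general $X$, each separable subspace lies in the closed span of some $K_0$ as above. Hence all separable closed subspaces of $X$ are reflexive, and so is $X$.

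Now we prove (i). Every finite-dimensional space is $2$-isomorphic to a quotient of some $\ell_1^n$, so we can take $C=4$ if $Y$ has no type $p>1$. Suppose then that $Y$ has type $p>1$. A finite-dimensional subspace of $X$ $2$-embeds into the span of finitely many points of $K$. We may therefore assume that $X$ is finite-dimensional and $Y$ is separable, provided that the constant we obtain depends only on $p$, $\tau$, $r$ and $D$.

Lemmas \ref{lm:type} and \ref{lm:stopping} give fields $V_j$ satisfying \eqref{eq:quotient} with such a constant $C$. Choose $k$ so that the convex hull of $e_1,\ldots,e_k$ contains $\frac12B_X$. Let $F$ be the span of $V_1,\ldots,V_k$, modulo null functions and normed by $\n{\cdot}_r$, and choose representatives of its elements linearly. The map which sends $s\in\Sigma$ to the function $V\mapsto\n{V(s)}^r$ is Bochner integrable in $C(S_F)$, and its integral is the constant $1$. This integral lies in the closed convex cone generated by the values of the map. Hence there are $s_1,\ldots,s_N\in\Sigma$ and $c_1,\ldots,c_N>0$ such that
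\[
\tfrac12\leq\sum_{l=1}^Nc_l\n{V(s_l)}^r\leq\tfrac32,\qquad V\in S_F.
\]
Thus $F$ $3$-embeds into $\ell_r^N(Z^*)$, and we obtain $k$ vectors of that space satisfying \eqref{eq:quotient} with constant $3C$. Extend their coordinates to elements of $Y^{**}$ of the same norm. This can only increase the norms of linear combinations, so \eqref{eq:quotient} persists. By local reflexivity, there are $k$ vectors in $\ell_r^N(Y)$ satisfying \eqref{eq:quotient} with constant $6C$. Therefore $X$ is $12C$-isomorphic to a subquotient of $\ell_r^N(Y)$, and hence of $L_r(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:main}]
Part (a) is contained in Theorem \ref{th:main}~(ii). For the rest we use part (i) with $r=2$, together with standard permanence properties, for which see \cite{HNVW,Pi16}. Type $p$ passes from $Y$ to all subquotients of $L_2(Y)$ with a uniform constant. So do martingale type $p$, martingale cotype $q$ and UMD. Each of these properties is an inequality involving finitely many vectors at a time, so it passes to $X$. This gives (b) and (f), and (e) follows by Pisier's renorming theorems.

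If $Y$ has non-trivial type and cotype $q$, then $L_2(Y)$ is $K$-convex and has cotype $q$. The duals of its subspaces then have type $q/(q-1)$ uniformly, so its subquotients have cotype $q$ uniformly. This gives (c). Finally, (d) follows from (b), (c) and Kwapie\'n's theorem.
\end{proof}

\section{The proof of Theorem \ref{th:converse}}\label{sec:converse}

We would like to apply Lemma \ref{lm:orbit} to the kernel of a quotient map, acting by translations. This group is not compact, so we first wrap $L_p$ around an infinite-dimensional torus. If $G$ is a compact abelian group with an invariant metric and $H$ is a closed subgroup, then $|\cdot|$ denotes the distance to $0$, both in $G$ and in $G/H$.

\begin{lemma}\label{lm:torus}
Let $1<p<\infty$ and let $X$ be a subquotient of $L_p$. There are a compact abelian group $G$ with an invariant metric, a bi-Lipschitz embedding $\iota:G\to L_p$, a closed subgroup $H\subseteq G$ and a Lipschitz homomorphism $\Theta:X\to G/H$ with the following property. For each finite-dimensional subspace $E\subseteq X$, there is $r(E)>0$ such that
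\[
|\Theta(x)|\geq\tfrac14\n{x}\qquad\text{whenever }\n{x}\leq r(E)\text{ and }\dist(x,E)\leq\tfrac16\n{x}.
\]
\end{lemma}

\begin{proof}
Let $Y$ be $L_p$, renormed so that it has a normalised $1$-unconditional basis $(h_k)$. Then $X$ is a subspace of a space $X_1$ that admits a surjective operator $Q:Y\to X_1$. Call $\xi\in X_1^*$ \emph{rational} if $Q^*\xi$ is a finite rational combination of the coordinate functionals $h_k^*$.

We may assume that the rational functionals are dense in $X_1^*$. Indeed, $X_1$ is separable and reflexive, so there is a biorthogonal system $(x_i,\xi_i)$ in $X_1\times X_1^*$ such that the $\xi_i$ have dense span. Choose finite rational combinations $\zeta_i$ of the $h_k^*$ so close to $Q^*\xi_i$ that
\[
Q'=Q+\sum_i(\zeta_i-Q^*\xi_i)\otimes x_i
\]
is bounded and still surjective. Then $(Q')^*\xi_i=\zeta_i$, and we replace $Q$ by $Q'$. After multiplying by a rational number, we may also assume that $\n{Q}\leq1$.

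Let $G=\prod_k\R/2^{-k}\Z$, and define $\kappa:Y\to G$ by $\kappa(y)=(h_k^*(y)+2^{-k}\Z)_k$. The formula
\[
|u|=\Big\|\sum_k\dist(u_k,0)\,h_k\Big\|=\min\{\n{y}:\kappa(y)=u\}
\]
gives an invariant metric that induces the product topology. By unconditionality,
\[
\iota(u)=\sum_k2^{-k}\exp(2\pi i2^ku_k)\,h_k
\]
is a bi-Lipschitz embedding of $G$ into the complexification of $Y$, which is isomorphic to $L_p$ as a real space. Let $H$ be the closure of $\kappa(\ker Q)$ and put $\Theta(Qy)=\kappa(y)+H$. This homomorphism is Lipschitz, by the open mapping theorem. With $\Gamma=Q(\ker\kappa)$, we have
\[
|\Theta(x)|=\inf\{\n{y}:Qy\in x+\Gamma\}\geq\dist(x,\Gamma).
\]

If $\xi\in B_{X_1^*}$ is rational, then $\xi(\Gamma)\subseteq c_\xi\Z$ for some $c_\xi>0$. Hence $|\Theta(x)|\geq|\xi(x)|$ whenever $\n{x}\leq c_\xi/2$. Given $E$, choose finitely many such $\xi$ with $\max_\xi|\xi(e)|\geq\frac12\n{e}$ for all $e\in E$, and let $r(E)=\min_\xi c_\xi/2$. If $x$ is as in the statement, then
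\[
|\Theta(x)|\geq\max_\xi|\xi(x)|\geq\tfrac12\cdot\tfrac56\n{x}-\tfrac16\n{x}=\tfrac14\n{x}.\qedhere
\]
\end{proof}

We also need the following known fact. We include a proof, along the lines of \cite{Pi78}.

\begin{lemma}\label{lm:Lambda}
For $1<s<2$, there is a quotient of $L_s$ whose finite-dimensional subspaces do not embed uniformly into $L_1$.
\end{lemma}

\begin{proof}
Let $s'>2$ be the conjugate exponent. Bourgain \cite{Bo89} proved that, for each $t>2$, there is a $\Lambda(t)$-set of integers which is not a $\Lambda(t')$-set for any $t'>t$. Taking $t<s'$, we get $\Lambda\subseteq\Z$ such that, on trigonometric polynomials with spectrum in $\Lambda$, the $L_2$-norm is equivalent to the $L_1$-norm but not to the $L_{s'}$-norm. Let $F$ be the quotient of complex $L_s(\mathbb{T})$ by $\{f:\hat f|_\Lambda=0\}$, and let $\chi_k\in F$ be the class of $e^{ikt}$, $k\in\Lambda$. As a real space, $F$ is isomorphic to a quotient of $L_s$.

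If its finite-dimensional subspaces embed uniformly into $L_1$, an ultraproduct argument gives a real-linear embedding $U_0$ of $F$ into some $L_1(\mu)$. Then $Uf=U_0f-iU_0(if)$ is a complex-linear embedding. Rotations of $\mathbb{T}$ act isometrically on $F$, so
\[
\Big\|\sum_kb_k\chi_k\Big\|\asymp\int_{\mathbb{T}}\int\Big|\sum_kb_ke^{ikt}U\chi_k\Big|\dd\mu\dd t\asymp\int\Big(\sum_k|b_kU\chi_k|^2\Big)^{1/2}\dd\mu.
\]
Hence $(\chi_k)$ is an unconditional basis of $F$. Its biorthogonal functionals, the characters $e^{-ikt}$, $k\in\Lambda$, are then unconditional in $L_{s'}(\mathbb{T})$. By Khintchine's inequality, the $L_{s'}$-norm and the $L_2$-norm are equivalent on their span, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:converse}]
(i) One implication is Theorem \ref{th:main}~(ii), with $Y=L_p$ and $r=p$. For the other, let $X$ be a subquotient of $L_p$ and apply Lemma \ref{lm:torus}. Take a dense sequence $(x_j)$ in $S_X$ and let $E_n=\aspan\{x_1,\ldots,x_n\}$. Choose $0<r_n\leq r(E_n)$ with $r_{n+1}\leq r_n/2$. The set
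\[
K=\Big\{\frac{1}{12}\sum_jt_jr_jx_j:0\leq t_j\leq1\Big\}
\]
is compact and generating. Given $0\neq x\in K-K$, there is $n$ with $r_{n+1}<\n{x}\leq r_n$. Then $\dist(x,E_n)\leq r_{n+1}/6\leq\n{x}/6$, so $|\Theta(x)|\geq\n{x}/4$. Thus $\Theta$ is a bi-Lipschitz embedding of $K$ into $G/H$. It follows that $\free{K}$ embeds into $\free{G/H}$. By Lemma \ref{lm:orbit}, the latter embeds into $\free{G}$, and hence into $\free{L_p}$.

(ii) Fix $s\in(p,2)$ and let $F$ be the quotient of $L_s$ given by Lemma \ref{lm:Lambda}. Choose an increasing sequence of finite-dimensional subspaces $E_n\subseteq F$ with dense union, and let $X$ be their $\ell_p$-sum. This space is superreflexive, and its finite-dimensional subspaces do not embed uniformly into $L_1$. Apply Lemma \ref{lm:torus} to $F$ and $s$, and put $r_n=r(E_n)/2$. The constants implicit in $\asymp$ below do not depend on $n$.

We first truncate the metric of $G$ at the scale $r_n$, using a familiar device (cf.~\cite{MN}). There is a linear map $S:L_s\to L_p$ such that $Sv$ has the distribution of $\n{v}\zeta$, where $\E e^{it\zeta}=e^{-|t|^s}$ \cite[Chapter 6]{AK}. For $t\geq0$, we have $\n{e^{it\zeta}-1}_p\asymp\min\{1,t\}$. Indeed, this norm is at most $\min\{2,t\n{\zeta}_p\}$. It is at least $\frac{2t}{\pi}\n{\zeta1_{\{|\zeta|\leq1\}}}_p$ for $t\leq1$, and at least $1-e^{-1}$ for $t\geq1$.

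Let $V$ be the complex space $L_p(G;L_p)$, where $G$ carries its Haar probability measure. The group $H$ acts on $V$ by translations. For $u\in G$, define a unit vector $\Psi_n(u)\in V$ by
\[
\Psi_n(u)(v)=\exp\big(iS\iota(v+u)/r_n\big),\qquad v\in G.
\]
Translation by $h\in H$ takes $\Psi_n(u)$ to $\Psi_n(u+h)$, and
\[
\n{\Psi_n(u)-\Psi_n(u')}\asymp\min\{1,|u-u'|/r_n\}.
\]
Define $\Phi_n:E_n\to V/H$ as follows. Let $\Phi_n(0)=\{0\}$ and, for $x\neq0$, let $\Phi_n(x)$ be the orbit of $\n{x}\Psi_n(u)$, where $u$ is any element of the coset $\Theta(r_nx/\n{x})$. For unit vectors $x,x'\in E_n$, Lemma \ref{lm:torus} gives
\[
d(\Phi_n(x),\Phi_n(x'))\asymp\min\{1,|\Theta(r_n(x-x'))|/r_n\}\asymp\n{x-x'}.
\]
In any normed space, unit vectors $z,z'$ and numbers $\alpha\geq\alpha'\geq0$ satisfy
\[
\n{\alpha z-\alpha'z'}\leq(\alpha-\alpha')+\alpha'\n{z-z'}\leq3\n{\alpha z-\alpha'z'}.
\]
Applying this in both $E_n$ and $V$, we get $d(\Phi_n(x),\Phi_n(x'))\asymp\n{x-x'}$ for all $x,x'\in E_n$.

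The compact group $H^\N$ acts coordinatewise on $\ell_p(V)\cong L_p$, continuously and by isometries. The distance between two orbits is the $\ell_p$-norm of the sequence of distances between their coordinate orbits. Hence $(x_n)\mapsto\prod_n\Phi_n(x_n)$ is a bi-Lipschitz embedding of $X$ into $\ell_p(V)/H^\N$. By Lemma \ref{lm:orbit}, $\free{X}$ embeds into $\free{L_p}$.
\end{proof}

We close with three questions that our methods do not settle. For $p=2$, the first has a positive answer, by \cite{CK} or Corollary \ref{co:main}.

\begin{problem}
Let $1<p<\infty$ and $p\neq2$. Does $\free{X}\cong\free{L_p}$ imply that $X\cong L_p$? Does $\free{X}\cong\free{\ell_p}$ imply that $X\cong\ell_p$?
\end{problem}

If $2<q<p<\infty$, then $\ell_q$ is a quotient of $L_p$. Theorem \ref{th:converse}~(i) then applies, so a negative answer to the next question would require an argument that does not work for all generating sets.

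\begin{problem}
Does $\free{\ell_q}$ embed into $\free{L_p}$ when $2<q<p<\infty$?
\end{problem}

Finally, bi-Lipschitz embeddings preserve the Radon--Nikod\'ym property, but quotient maps do not.

\begin{problem}
Suppose that $\free{X}$ embeds into $\free{Y}$ and that $Y$ has the Radon--Nikod\'ym property. Must $X$ have it too?
\end{problem}

\end{document}
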